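\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Iso}{Iso}
\newcommand{\cspn}{\overline{\operatorname{span}}\,}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{Non-uniqueness of Cartan subalgebras and twisted groupoid models}
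\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a separable, simple, non-elementary $C^*$-algebra. We prove that if $A$ has a Cartan subalgebra, then it has continuum many pairwise non-isomorphic ones. If it has one with Cantor spectrum, then it has continuum many pairwise non-conjugate ones with Cantor spectrum. Both statements hold for $C^*$-diagonals in every separable $C^*$-algebra that is not of type~I, and the first extends to $\Gamma$-Cartan pairs with the grading held fixed. Neither nuclearity nor $\mathcal Z$-stability is assumed. In particular, no minimal topologically free action of a countable group on an infinite compact metrizable space is determined up to continuous orbit equivalence by its reduced crossed product.
\end{abstract}
\maketitle

\section{Introduction}

An operator algebra built from a dynamical system comes with a distinguished abelian subalgebra, and the two together often determine the orbit structure of the system. Whether the algebra alone does so is a question about the uniqueness of that subalgebra. For von Neumann algebras the answer can be yes. Ozawa and Popa \cite{OP} found the first II$_1$ factors with a unique Cartan subalgebra up to unitary conjugacy, and Popa and Vaes \cite{PV} proved that every free ergodic probability measure preserving action of a non-abelian free group gives such a factor. We study the same question for $C^*$-algebras.

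\begin{definition}[\cite{Kum,Ren}]
A \emph{Cartan subalgebra} of a $C^*$-algebra $A$ is a maximal abelian subalgebra $D$ which contains an approximate unit for $A$, is the range of a faithful conditional expectation, and whose normalizers span a dense subspace of $A$. It is a \emph{$C^*$-diagonal} if, in addition, its pure states extend uniquely to states of $A$. Two Cartan subalgebras are \emph{conjugate} if an automorphism of $A$ carries one onto the other.
\end{definition}

Kumjian \cite{Kum} and Renault \cite{Ren} showed that a Cartan subalgebra amounts to a presentation of $A$ as the reduced $C^*$-algebra of a twist over an effective \'etale groupoid. Brown, Fuller, Pitts and Reznikoff \cite{BFPR} extended this to algebras graded by a discrete abelian group $\Gamma$. They call $(A,D)$ a \emph{$\Gamma$-Cartan pair} if $D$ is Cartan in the degree zero subalgebra $A_0$ and its normalizers densely span $A$. They prove that the algebra, the grading and $D$ together determine a graded twist. Each of these rigidity theorems takes $D$ as part of the data.

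Li and Renault \cite{LR} asked to what extent $D$ is determined by $A$. Uniqueness holds for some type~I algebras, such as the compact operators and $C(S^3,M_n)$, and fails for others; see \cite{LR,BR,KS}. Among simple algebras, non-uniqueness is known in the following cases.
\begin{itemize}
\item A unital $\mathcal Z$-stable algebra having a Cartan subalgebra with finite-dimensional spectrum has infinitely many non-isomorphic ones \cite{LR}. So does every classifiable algebra \cite{Li20}. See \cite{Bla} for earlier examples in the CAR algebra.
\item Crossed products of Cantor minimal $\Z$-systems have continuum many non-conjugate diagonals with Cantor spectrum \cite{GPS95,BH,Sug}. There are related results for Kirchberg algebras \cite{Suz,LR,Kom}.
\item Kopsacheilis and Winter \cite{KW} found a countably infinite family of non-conjugate diagonals with Cantor spectrum in the CAR algebra.
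\end{itemize}
These results rely on classification theorems or on tensorial absorption. They do not reach general crossed products by non-amenable groups, which is where the von Neumann theory suggests looking for uniqueness. As far as we know, it has been open whether any separable simple $C^*$-algebra, other than an algebra of compact operators, has a unique Cartan subalgebra up to conjugacy.

We show that none does. By Theorem~\ref{mainthm1}, \emph{a separable $C^*$-algebra with a Cartan subalgebra and no essential ideal of type~I has continuum many pairwise non-isomorphic Cartan subalgebras}. For $C^*$-diagonals it is enough that the algebra not be of type~I. The theorem also covers $\Gamma$-Cartan pairs, so fixing the grading does not restore uniqueness.

Nor does it help to allow only Cantor spectrum. Under the same hypotheses, Theorem~\ref{mainthm2} says that \emph{if there is one Cartan subalgebra, or one diagonal, with Cantor spectrum, then there are continuum many pairwise non-conjugate ones}. For crossed products we can usually keep the acting group as well. If a countable group is not locally finite, then each of its free minimal Cantor actions has the same reduced crossed product as continuum many others, no two of which are continuously orbit equivalent (Corollary~\ref{actions}).

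All of these results are proved in the same way. We enlarge $A$ to an algebra $B$ by adjoining elements that belong to $A$ away from a small compact subset $K$ of the unit space. Recurrence provides unitaries, concentrated near $K$, that move the new elements back into $A$. A quasicentral approximate unit spreads these unitaries along the orbits until they almost commute with $A$. This is a norm estimate and requires no amenability. An intertwining argument then gives $A\cong B$.

Several ingredients come from earlier work. Central sequences in general $C^*$-algebras were constructed in a similar spirit by Akemann and Pedersen \cite{AP} and by Ando and Kirchberg \cite{AK}. Altering a groupoid along a small closed \'etale set is an idea of Giordano, Putnam and Skau \cite{GPS04}. Blowing up an orbit into intervals goes back to Floyd \cite{Flo}; Deeley, Putnam and Strung \cite{DPS} studied such extensions of Cantor minimal $\Z$-systems with a view to their $C^*$-algebras. Our towers are modelled on Glimm's \cite{Gli}, and Section~\ref{folding} is modelled on the paper-folding system used in \cite{KW}.

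Section~\ref{prelim} fixes notation, and Section~\ref{local} contains the isomorphism criterion. The two main theorems are proved in Sections~\ref{blowup} and~\ref{cantor}. Section~\ref{ex} gives examples.

\section{Preliminaries}\label{prelim}

\subsection{\'Etale groupoids}
All groupoids in this paper are second countable, locally compact and Hausdorff. Let $G$ be \'etale, with unit space $X$ and range and source maps $r,s$. We fix a metric on $X$. We write $Gx=s^{-1}(x)$, $xGx$ for the isotropy group at $x$, $\Iso(G)$ for the union of the isotropy groups, and $G|_U=r^{-1}(U)\cap s^{-1}(U)$. An open bisection $S$ induces a homeomorphism $\alpha_S\colon s(S)\to r(S)$. The groupoid is \emph{principal} if $\Iso(G)=X$, and \emph{effective} if the interior of $\Iso(G)$ is $X$.

Call $x\in X$ \emph{regular} if $xGx$ lies in the interior of $\Iso(G)$. The regular points are comeagre, because the boundary of the closed set $\Iso(G)$ is nowhere dense and countably many open bisections cover $G$. Thus $G$ is effective exactly when the points with trivial isotropy are dense, and they are then comeagre. Call $x$ \emph{recurrent} for a subgroupoid $R$ if it lies in the closure of $r(Rx)\setminus\{x\}$.

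\subsection{Twists}
We follow \cite[\S2]{BFPR} for twists and their $C^*$-algebras.

\medskip\noindent\textbf{Standing Assumptions.}
\emph{$\Sigma\to G$ is a twist over an \'etale groupoid with unit space $X$, $\Gamma$ is a discrete abelian group, and $c\colon G\to\Gamma$ is a continuous homomorphism such that $R:=c^{-1}(0)$ is effective. We put $A=C_r^*(\Sigma;G)$ and $D=C_0(X)$.}
\medskip

The map $c$ induces an action of $\hat\Gamma$ on $A$, with fixed point algebra $A_0$. The ungraded case is $\Gamma=\{0\}$, $R=G$. Elements of $A$ are sections of the line bundle associated with $\Sigma$. Let $\sN$ be the set of continuous sections that are compactly supported in an open bisection on which $c$ is constant. These are homogeneous normalizers of $D$, and they span a dense subspace of $A$. We use the following known results.

\begin{thm}[{\cite{Kum}, \cite{Ren}, \cite[\S\S4--6]{BFPR}}]\label{known}
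Under the standing assumptions, $(A,D)$ is a $\Gamma$-Cartan pair and $A_0$ is the reduced $C^*$-algebra of the restriction of $\Sigma$ to $R$. Every separable $\Gamma$-Cartan pair is equivariantly isomorphic to one of this form.

If $\Gamma=\{0\}$, then the open support of each normalizer $n$ is a bisection, and so induces a partial homeomorphism $\alpha_n$ of $X$. In this case $G$ is the groupoid of germs of the $\alpha_n$, so it is an isomorphism invariant of $(A,D)$, and $D$ is a $C^*$-diagonal if and only if $G$ is principal.
\end{thm}

The hypotheses of the main theorems enter only through the next lemma.

\begin{lemma}\label{recurrent}
\begin{enumerate}
\item If $A_0$ has no essential ideal of type~I, then some regular point of $X$ is recurrent for $R$.
\item If $G$ is principal and $A$ is not of type~I, then some point is recurrent for $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
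(1) Let $\Omega$ be the union of the open sets $U\subseteq X$ with $R|_U=U$. For each such $U$, the abelian algebra $C_0(U)$ is hereditary in $A_0$. So the ideal of $A_0$ generated by $C_0(\Omega)$ is of type~I \cite[\S6.1]{Ped}. If $\Omega$ were dense, this ideal would be essential, since the expectation onto $D$ is faithful. Hence $U_0=X\setminus\overline\Omega$ is non-empty. As $R$ is effective, each non-empty open subset of $U_0$ contains two distinct points of one $R$-orbit. The open sets
\[\{y\in U_0: 0<\dist(r(\gamma),y)<1/k\text{ for some }\gamma\in Ry\},\qquad k\ge1,\]
are therefore dense in $U_0$. By Baire's theorem their intersection contains a regular point.

(2) Suppose that no point is recurrent, so that every orbit is discrete. Let $\psi$ be an irreducible representation of $A$. Write $D\cap\ker\psi=C_0(X\setminus C)$, with $C$ closed, invariant and non-empty. By irreducibility, any two non-empty relatively open invariant subsets of $C$ meet. By Baire's theorem $C$ has a dense orbit, and a point $y$ of that orbit is isolated in $C$. The projection $p=\psi(d)\neq0$ is the same for all $d\in D$ with $d|_C=1_{\{y\}}$. Given $n\in\sN$, we have $dnd\in D$ once $\supp d$ is small, because $yGy$ is trivial. So $p\psi(A)p=\C p$, and $p$ has rank one. Thus $A$ is of type~I.
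\end{proof}

\subsection{Extensions of the unit space}\label{ext}
Let $K\subseteq X$ be compact and nowhere dense, and let $Z$ be a compact metrizable space with base point $z_0$. Let $f\colon X\setminus K\to Z$ be continuous and equal to $z_0$ outside a compact subset of $X$. We describe the smallest extension of $X$ on which $G$ acts and $f$ becomes continuous.

The set $X_0=X\setminus r(s^{-1}(K))$ is invariant and comeagre. Let $C_0(Y)$ be the $C^*$-subalgebra of $C_b(X_0)$ generated by the functions
\begin{equation}\label{gens}
d\cdot(\varphi\circ f\circ\alpha_S),\qquad S\text{ an open bisection},\quad d\in C_c(s(S)),\quad\varphi\in C(Z).
\end{equation}
It is separable and contains $D$ non-degenerately, so there is a proper surjection $\rho\colon Y\to X$. Evaluation embeds $X_0$ as a dense subspace of $Y$. The map $f|_{X_0}$ extends to a continuous map $F\colon Y\to Z$, and $F=f\circ\rho$ off $\rho^{-1}(K)$.

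Composition with $\alpha_S$ carries $C_0(r(S))C_0(Y)$ onto $C_0(s(S))C_0(Y)$. So $\alpha_S$ lifts to a homeomorphism $\rho^{-1}(s(S))\to\rho^{-1}(r(S))$. By the density of $X_0$, these lifts define an action of $G$ on $Y$. Put $H=G\ltimes Y$, pull $\Sigma$ and $c$ back to $H$, and let $B$ be the reduced $C^*$-algebra of the resulting graded twist.

\begin{lemma}\label{extlemma}
\begin{enumerate}
\item The points of $\rho^{-1}(x)$ are separated by the maps $y\mapsto F(\gamma y)$, where $\gamma\in Gx$ and $r(\gamma)\in K$. In particular, $\rho$ is one-to-one over $X_0$.
\item $H$ satisfies the standing assumptions. If $G$ is principal, or minimal, then so is $H$.
\item $A$ embeds equivariantly in $B$, and $B$ is generated by $A$ and the functions $\varphi\circ F$ with $\varphi\in C_0(Z\setminus\{z_0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), restrict the generators \eqref{gens} to $\rho^{-1}(x)$. For (2), the points of $X_0$ with trivial isotropy in $R$ are dense in $Y$, so $R\ltimes Y$ is effective. Principality clearly passes to $H$. If $G$ is minimal, then a non-empty closed invariant subset of $Y$ maps onto $X$, so it contains $X_0$ and equals $Y$.

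For (3), pull sections back along the proper surjection $H\to G$. This is isometric, because the regular representation at $y$ restricts to the regular representation at $\rho(y)$. The functions \eqref{gens} are linear combinations of elements of $D$ and elements $n^*(\varphi\circ F)n$ with $n\in\sN$ and $\varphi(z_0)=0$. Finally, $C_0(Y)\sN$ spans a dense subspace of $B$.
\end{proof}

\section{Isomorphisms from local unitaries}\label{local}

In this section $B$ is any separable $C^*$-algebra containing $A$, with an action of $\hat\Gamma$ that extends the action on $A$. We write $B_0$ for its fixed point algebra and $B_0^+$ for the unitization of $B_0$. The first lemma is the one-sided form of Elliott's intertwining argument \cite[Proposition~2.3.5]{Ror}. We recall the proof in order to keep track of the action.

\begin{lemma}\label{intertwine}
Suppose that $v_k\in B_0^+$ are unitaries with $\|[v_k,a]\|\to0$ for all $a\in A$ and $\dist(v_k^*bv_k,A)\to0$ for all $b\in B$. Then $A$ and $B$ are equivariantly isomorphic.
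\end{lemma}

\begin{proof}
Let $(a_i)$ and $(b_i)$ be dense sequences in $A$ and $B$. Inductively choose terms $u_k$ of the given sequence, and $a_{i,k}\in A$ for $i\le k$, so that, with $U_k=u_1\cdots u_k$,
\[\|U_k^*b_iU_k-a_{i,k}\|<2^{-k},\quad \|[u_k,a_i]\|<2^{-k}\quad(i\le k),\qquad \|[u_k,a_{i,l}]\|<2^{-k}\quad(i\le l<k).\]
Then $\theta(a)=\lim_k U_kaU_k^*$ defines an isometric equivariant $*$-homomorphism $A\to B$. It is onto because $\|\theta(a_{i,k})-b_i\|\le2^{1-k}$.
\end{proof}

We shall show that the commutation condition need only be checked near a suitable compact set.

\begin{definition}
Let $K\subseteq X$ be compact, and put $J=C_c(X\setminus K)$. An open bisection $S$ \emph{preserves} $K$ if $\alpha_S(K\cap s(S))=K\cap r(S)$. Let $\sN_K$ consist of the elements of $\sN$ supported in such a bisection.
\begin{enumerate}
\item $K$ is \emph{\'etale} if each element of $G|_K$ lies in an open bisection that preserves $K$.
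\item An element $g\in B$ is \emph{$K$-local} if $gJ\subseteq JA$ and $g^*J\subseteq JA$.
\item A bounded sequence $(h_l)$ of self-adjoint elements of $B_0$ is \emph{$K$-central} if $\|dh_l-h_l\|\to0$ for all $d\in D$ with $d|_K=1$, and $\|[n,h_l]\|\to0$ for all $n\in\sN_K$.
\item A sequence of unitaries $(w_l)$ is \emph{$K$-admissible} if $w_l=\exp(ih_{1,l})\cdots\exp(ih_{m,l})$ for a fixed $m$ and $K$-central sequences $(h_{1,l}),\dots,(h_{m,l})$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{spread}
Let $K$ be \'etale and let $(w_l)$ be $K$-admissible. Let $\sF\subseteq A$ be finite, let $\sG\subseteq B$ be a finite set of $K$-local elements, and let $\eps>0$. Then there are unitaries $v_l\in B_0^+$ such that, for all large $l$,
\[\|[v_l,a]\|<\eps\quad(a\in\sF)\qquad\text{and}\qquad\|v_l^*gv_l-w_l^*gw_l\|<\eps\quad(g\in\sG).\]
\end{lemma}

\begin{proof}
Represent $B_\infty=\ell^\infty(B)/c_0(B)$ faithfully on a Hilbert space, and identify $B$ with the constant sequences. Let $h_1,\dots,h_m\in B_\infty$ be the classes of the $K$-central sequences defining $(w_l)$, and put $w=\exp(ih_1)\cdots\exp(ih_m)$. Let $p$ be the projection onto the closed span of the ranges of the $h_j$. Then $p$ commutes with $\sN_K$. Also $dp=p$ whenever $d\in D$ and $d|_K=1$, and consequently $Jp=0$.

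Since $K$ is \'etale, $G$ is covered by open bisections which preserve $K$, or whose range misses $K$, or whose source misses $K$. By a partition of unity,
\begin{equation}\label{three}
\text{each $n\in\sN$ is a finite sum of elements of $\sN_K\cup J\sN\cup\sN J$ of the same degree as $n$.}
\end{equation}
Hence $pAp\subseteq\cspn\sN_Kp$. It follows that $I=\cspn ApA$ is a $C^*$-algebra containing $p$. Moreover, \eqref{three} gives
\begin{equation}\label{offK}
(1-p)I=\cspn JI.
\end{equation}
Let $I_0$ be the closed span of the elements $n_1pn_2^*$, where $n_1,n_2\in\sN$ have the same degree. By \eqref{three}, this is a $C^*$-subalgebra of $I$ containing $p$. It contains $npn^*$ for all $n\in\sN$, so its approximate units are approximate units for $I$.

Let $M$ be the von Neumann algebra generated by $A$, $p$ and $1$. The corner $pMp$ is generated by $pAp$, so it commutes with each $h_j$. Its commutant on the range of $p$ is $M'p$ \cite[Part~I, Chapter~2]{Dix}. We may therefore choose self-adjoint $\tilde h_j\in M'$ with $\tilde h_jp=h_j$. Since $n_1pn_2^*\tilde h_j=n_1h_jn_2^*$,
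\begin{equation}\label{back}
\text{for $T\in I_0$, the operator $T\tilde h_j$ lies in $B_\infty$ and is represented by a sequence in $B_0$.}
\end{equation}

Let $g\in\sG$. By \eqref{offK} and $K$-locality, left multiplication by $g$ or $g^*$ maps $(1-p)I$ into itself. So $\hat g=(1-p)g(1-p)$ multiplies $I$ into $I$ on both sides. For $T'\in(1-p)I(1-p)$ we have $gT'=\hat gT'\in I$ and $T'g=T'\hat g\in I$. As $\tilde h_j$ commutes with $I$, we obtain
\begin{equation}\label{commg}
[g,T'\tilde h_j]=[g,T']\tilde h_j=[\hat g,p+T']\tilde h_j.
\end{equation}

Now $I$ is an ideal in the $C^*$-algebra generated by $I$, $A$ and the elements $\hat g$. Consider the operators $T=p+T'$, with $T'$ a positive contraction in $(1-p)I_0(1-p)$. They form a convex set containing an approximate unit for $I$. The convex hull of an approximate unit for an ideal contains a quasicentral one \cite[\S1]{Arv}. So, with $L=\sum_j\|\tilde h_j\|$, we can choose such a $T$ satisfying
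\[L\|[a,T]\|<\eps\quad(a\in\sF),\qquad L\|[\hat g,T]\|<\eps\quad(g\in\sG).\]
Put
\[v=\exp(iT\tilde h_1)\cdots\exp(iT\tilde h_m),\qquad v'=\exp(iT'\tilde h_1)\cdots\exp(iT'\tilde h_m).\]
We have $T\tilde h_j=h_j+T'\tilde h_j$, and the two summands lie in the corners of $p$ and $1-p$. Hence $v=v'w$. Recall that $\|[b,\exp(ih)]\|\le\|[b,h]\|$ for self-adjoint $h$. Since $[a,T\tilde h_j]=[a,T]\tilde h_j$, we get $\|[a,v]\|<\eps$ for $a\in\sF$. By \eqref{commg}, $\|[g,v']\|<\eps$, and so $\|v^*gv-w^*gw\|<\eps$ for $g\in\sG$. Finally, use \eqref{back} to lift each $T\tilde h_j$ to a self-adjoint sequence in $B_0$, and exponentiate to obtain $(v_l)$.
\end{proof}

\begin{thm}\label{criterion}
Let $K\subseteq X$ be compact and \'etale, and suppose that $B$ is generated by $A$ and a set $\sG$ of $K$-local elements. Suppose that for every finite $\sG_0\subseteq\sG$ and $\eps>0$ there is a $K$-admissible sequence $(w_l)$ with
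\[\limsup_l\,\dist(w_l^*gw_l,A)\le\eps\qquad(g\in\sG_0).\]
Then $A$ and $B$ are equivariantly isomorphic.
\end{thm}

\begin{proof}
We may assume that $\sG$ is countable. Lemma~\ref{spread} gives unitaries $v_k\in B_0^+$ which asymptotically commute with $A$ and satisfy $\dist(v_k^*gv_k,A)\to0$ for $g\in\sG$. The elements $b\in B$ with $\dist(v_k^*bv_k,A)\to0$ form a $C^*$-algebra containing $A$ and $\sG$. So Lemma~\ref{intertwine} applies.
\end{proof}

\section{$\Gamma$-Cartan pairs from blown-up orbits}\label{blowup}

Throughout this section, $x\in X$ is a regular point that is recurrent for $R$, and $Z$ is a compact metrizable absolute retract with base point $z_0$. We shall replace each point in the orbit of $x$ by a copy of $Z$ without changing the graded $C^*$-algebra.

\subsection{Two lemmas}
The first lemma is an elementary case of Dadarlat's stable uniqueness theorem for homotopic $*$-homomorphisms \cite{Dad}.

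\begin{lemma}\label{matrix}
Let $\Phi\subseteq C(Z)$ be finite and let $\eps>0$. There are points $\zeta_1,\dots,\zeta_N\in Z$, a continuous map $W\colon Z\to U(N+1)$, and constant matrices $C_\varphi$ such that
\[\|W(z)^*\diag(\varphi(z),\varphi(\zeta_1),\dots,\varphi(\zeta_N))W(z)-C_\varphi\|<\eps\qquad(z\in Z,\ \varphi\in\Phi).\]
\end{lemma}

\begin{proof}
For two lists of continuous maps from a compact space to $Z$, write $(g_1,\dots,g_n)\sim_\eps(g_1',\dots,g_n')$ if one continuous unitary conjugates $\diag(\varphi\circ g_i)$ to within $\eps$ of $\diag(\varphi\circ g_i')$ for every $\varphi\in\Phi$. Call $g$ \emph{stably constant} if for each $\eps>0$ there are lists $\sigma,\tau$ of constant maps with $(g,\sigma)\sim_\eps\tau$. This property is preserved by precomposition and by uniform limits. We must prove it for the identity map of $Z$. Since $Z$ is a retract of the Hilbert cube, its identity map is a uniform limit of maps that factor through finite-dimensional cubes. So it suffices to treat maps $g\colon[0,1]^d\to Z$. We use induction on $d$, the case $d=0$ being trivial.

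Write $g=g(t,y)$ with $t\in[0,1]$. Choose $N$ so that each $\varphi\circ g$ changes by less than $\eps$ when $t$ changes by at most $1/N$, and put $g_j(t,y)=g(j/N,y)$. We claim that
\begin{equation}\label{shuffle}
(g,g_1,\dots,g_N)\sim_{2\eps}(g_0,g_1,\dots,g_N).
\end{equation}
At $t=k/N$, use the permutation matrix that reorders the first list as $(g_1,\dots,g_k,g,g_{k+1},\dots,g_N)$. For $(k-1)/N\le t\le k/N$, interpolate by a path from the identity to the transposition in the copy of $U(2)$ acting on the adjacent entries $g,g_k$. On that $2\times2$ block, both sides are within $\eps$ of the scalar $\varphi\circ g_k$. The remaining diagonal entries differ by less than $\eps$. This proves \eqref{shuffle}.

By induction, $(g_j,\sigma_j)\sim_\eps\tau_j$ for constant lists $\sigma_j,\tau_j$. Then
\begin{align*}
(g,\tau_1,\dots,\tau_N,\sigma_0)&\sim_\eps(g,g_1,\dots,g_N,\sigma_0,\dots,\sigma_N)\\
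&\sim_{2\eps}(g_0,\dots,g_N,\sigma_0,\dots,\sigma_N)\sim_\eps(\tau_0,\dots,\tau_N).\qedhere
\end{align*}
\end{proof}

The second lemma deals with the isotropy at $x$, and has no content when $G$ is effective. For each $\beta\in xGx$, fix an open bisection $S_\beta\subseteq\Iso(G)$ containing $\beta$, on which $c$ is constant and which has a continuous lift to $\Sigma$. Write $\tilde\beta(y)$ for the lifted element with source $y\in s(S_\beta)$. Fix $u_\beta\in\sN$, supported in $S_\beta$, which near $\beta$ is the unit section determined by this lift.

If $S$ is an open bisection of $R|_{s(S_\beta)}$, then $S^{-1}S_\beta SS_\beta^{-1}$ is an open subset of $\Iso(R)$, so it consists of units. Hence there is a continuous homomorphism $\omega_\beta\colon R|_{s(S_\beta)}\to\T$ with
\begin{equation}\label{phase}
\tilde\beta(r(\gamma))\,\tilde\gamma=\omega_\beta(\gamma)\cdot\tilde\gamma\,\tilde\beta(s(\gamma))\qquad\text{for every lift $\tilde\gamma\in\Sigma$ of $\gamma$.}
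\end{equation}

\begin{lemma}\label{returns}
There are $\gamma_j\in Rx$ whose ranges $x_j$ are distinct, differ from $x$ and converge to $x$, such that $\omega_\beta(\gamma_j)\to1$ for every $\beta\in xGx$.
\end{lemma}

\begin{proof}
As $xGx$ is countable, a diagonal argument reduces us to finitely many $\beta$. Combine the corresponding $\omega_\beta$ into one homomorphism $\omega\colon R|_U\to\T^n$, where $U$ is an open neighbourhood of $x$. Let
\[R_k=\{\gamma\in(R|_U)x: 0<\dist(r(\gamma),x)<1/k\},\qquad L=\bigcap_k\overline{\omega(R_k)}.\]
By recurrence, $L$ is non-empty. Let $\lambda,\lambda'\in L$ and $k\ge1$. Choose $\gamma\in R_k$ with $\omega(\gamma)$ close to $\lambda$, and an open bisection $S\subseteq R|_U$ containing $\gamma$. If $k'$ is large and $\gamma'\in R_{k'}$ has $\omega(\gamma')$ close to $\lambda'$, then $S\gamma'\in R_k$ and $\omega(S\gamma')$ is close to $\lambda\lambda'$. So $L$ is a closed subsemigroup of a compact group, and therefore contains $1$.
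\end{proof}

\subsection{The blow-up}
Choose pairwise disjoint open sets $O_j\ni x_j$ which miss $x$, lie in a fixed compact set, and have diameters tending to $0$. Choose $\psi_j\in C_c(O_j)$ with $0\le\psi_j\le1$ and $\psi_j(x_j)=1$. Let $(z_j)_{j\ge1}$ be a sequence in $Z$ all of whose tails are dense. Let $\lambda_j\colon[0,1]\to Z$ parametrize an arc from $z_0$ to $z_j$, or be constant if $z_j=z_0$. Define
\[f=\lambda_j\circ\psi_j\ \text{ on }O_j,\qquad f=z_0\ \text{ on the rest of }X\setminus\{x\}.\]
This map is continuous on $X\setminus\{x\}$. Apply Section~\ref{ext} with $K=\{x\}$ to obtain $\rho\colon Y\to X$, $F$ and $B$.

By the density of $X_0$, each $S_\beta$ acts trivially on $\rho^{-1}(s(S_\beta))$. So $F$ is injective on $\rho^{-1}(x)$, by Lemma~\ref{extlemma}(1). It maps $\rho^{-1}(x)$ onto $Z$, because $f(x_j)=z_j$ and $\rho$ is proper. We use $F$ to identify $\rho^{-1}(x)$ with $Z$.

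\begin{prop}\label{blowiso}
The algebras $A$ and $B$ are equivariantly isomorphic.
\end{prop}

\begin{proof}
The set $K=\{x\}$ is \'etale, and the generators $\varphi\circ F$ in Lemma~\ref{extlemma}(3) are $K$-local. We verify the remaining hypothesis of Theorem~\ref{criterion}.

Let $\Phi\subseteq C_0(Z\setminus\{z_0\})$ be finite, let $\eps>0$, and apply Lemma~\ref{matrix}. Since $Z$ is contractible, $W=\exp(ia_1)\cdots\exp(ia_m)$ for some self-adjoint $a_j\in C(Z,M_{N+1})$. Enumerate $xGx$ and fix $l\ge1$. Put $S_0=X$. We can choose open bisections $S_1,\dots,S_N\subseteq R$ through suitable distinct terms of $(\gamma_j)$, elements $n_i\in\sN$ supported in $S_i$, and an open neighbourhood $V$ of $x$, such that:
\begin{itemize}
\item $n_i^*n_i=1$ on $V$, for $0\le i\le N$;
\item the sets $\alpha_{S_i}(V)$ are pairwise disjoint and lie within $1/l$ of $x$;
\item $|\varphi\circ f-\varphi(\zeta_i)|<\eps$ on $\alpha_{S_i}(V)$, for $i\ge1$ and $\varphi\in\Phi$;
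\item $|\omega_\beta-1|<1/l$ on each $S_iV$, for the first $l$ elements $\beta$ of $xGx$.
\end{itemize}
Then $\kappa(b)=\sum_{i,k}n_ib_{ik}n_k^*$ defines a $*$-homomorphism $\kappa\colon M_{N+1}(C_0(\rho^{-1}(V)))\to B_0$. Choose $\chi,\eta\in C_c(V)$ with values in $[0,1]$, such that $\eta=1$ near $x$ and $\chi=1$ on $\supp\eta$. Put
\[h_{j,l}=\kappa(\chi\cdot(a_j\circ F)),\qquad w_l=\exp(ih_{1,l})\cdots\exp(ih_{m,l}).\]

We check that $(h_{j,l})_l$ is $K$-central. Its terms are bounded by $\|a_j\|$. Their supports shrink to $x$, so each $d\in D$ acts on them asymptotically as the scalar $d(x)$, on either side. For large $l$, \eqref{phase} gives $u_\beta\kappa(b)=\kappa(\Omega b\Omega^*)u_\beta$, where $\Omega$ is the diagonal unitary with entries $y\mapsto\omega_\beta(S_i\rho(y))$. Since $\|\Omega-1\|\le1/l$, we get $\|[u_\beta,h_{j,l}]\|\to0$. Every element of $\sN_K$ has the form $u_\beta d+n'$, where $d\in D$ and the source and range of $\supp n'$ miss $x$. So the sequence is $K$-central.

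Let $\varphi\in\Phi$ and $g=\varphi\circ F$. On $\rho^{-1}(V)$ define
\[\Delta=\diag(g\circ\alpha_{S_0},\dots,g\circ\alpha_{S_N}),\qquad W_\chi=\exp(i\chi\cdot(a_1\circ F))\cdots\exp(i\chi\cdot(a_m\circ F)).\]
Then $g\kappa(b)=\kappa(\Delta b)$, $\kappa(b)g=\kappa(b\Delta)$ and $w_l=1+\kappa(W_\chi-1)$. Hence
\[w_l^*gw_l=\big(g-\kappa(\eta\Delta)\big)+\kappa\big((1-\eta)(W_\chi^*\Delta W_\chi-\Delta)\big)+\kappa(\eta W_\chi^*\Delta W_\chi).\]
The first term equals $g(1-\sum_in_i\eta n_i^*)$, which vanishes over a neighbourhood of $x$. As $F=f\circ\rho$ off $\rho^{-1}(x)$, it belongs to $D$. For the same reason, the second term belongs to $\kappa(M_{N+1}(C_0(V)))\subseteq A$. Over $\supp\eta$ we have $W_\chi=W\circ F$, so the third term is within $2\eps$ of $\kappa(\eta C_\varphi)\in A$. Thus $\dist(w_l^*gw_l,A)\le2\eps$ for all $l$.
\end{proof}

\subsection{Distinguishing the spectra}
The space $X$ may already contain a copy of every compact metrizable space, so we cannot expect to read off $Z$ from $Y$. We use a counting argument instead.

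For a non-empty set $T\subseteq\{3,4,\dots\}$, let $Z_T\subseteq\mathbb R^2$ consist of $[-1,1]\times\{0\}$ together with, for each $n\in T$, $n-2$ distinct segments of length $4^{-n}$ running from $(1/n,0)$ into the open upper half-plane. This is a dendrite, and hence an absolute retract \cite[Chapter~V]{Bor}. Put $z_0=(-1,0)$ and $Z_T^+=Z_T\setminus([-1,0)\times\{0\})$. If $C$ is connected and $Z_T^+\subseteq C\subseteq Z_T$, then
\begin{equation}\label{recoverT}
T=\{n\ge3: C\setminus\{z\}\text{ has exactly $n$ components for some }z\in C\}.
\end{equation}
Let $Y_T$ be the space $Y$ constructed above with $Z=Z_T$.

\begin{lemma}\label{count}
Each topological space is homeomorphic to $Y_T$ for at most countably many $T$.
\end{lemma}

\begin{proof}
We may assume that the space is second countable. Fix a countable base $\mathcal B$ for it which is closed under finite unions. Call a subset $C$ \emph{marked} if there are $U,U',U''\in\mathcal B$ such that $C$ is the only component of $U$ meeting both $U'$ and $U''$. There are countably many marked sets. By \eqref{recoverT}, it suffices to show that, under any identification of the space with $Y_T$, some marked set lies between $Z_T^+$ and $Z_T=\rho^{-1}(x)$.

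Let $I'=(1/2,1)\times\{0\}$, and let $I''$ be one of the attached segments with its foot removed. These sets are open in $Z_T$ and contained in $Z_T^+$. No arc starting at $z_0$ meets both. The open set $\Omega=F^{-1}(Z_T\setminus\{z_0\})$ is the union of $Z_T\setminus\{z_0\}$ and the sets
\[\Omega_j=\Omega\cap\rho^{-1}(O_j)=\Omega\cap\rho^{-1}(\supp\psi_j),\]
each of which is clopen in $\Omega$. By compactness there is $U\in\mathcal B$ with $Z_T^+\subseteq U\subseteq\Omega$. Choose $U',U''\in\mathcal B$, both meeting $Z_T^+$, with $F(U')\subseteq I'$ and $F(U'')\subseteq I''$.

A component of $U$ that meets $\Omega_j$ lies in $\Omega_j$. Its image under $F$ then lies in the arc $\lambda_j$, so it cannot meet both $U'$ and $U''$. Every other component lies in $Z_T$, and if it meets $U'$ then it meets $Z_T^+$. Hence the component containing $Z_T^+$ is marked and lies in $Z_T$.
\end{proof}

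We can now prove the first main theorem.

\begin{thm}\label{mainthm1}
Let $A$ be a separable $C^*$-algebra.
\begin{enumerate}
\item If $A$ has a Cartan subalgebra and no essential ideal of type~I, then $A$ has continuum many pairwise non-isomorphic Cartan subalgebras.
\item If $A$ has a $C^*$-diagonal and is not of type~I, then $A$ has continuum many pairwise non-isomorphic $C^*$-diagonals.
\item If $(A,D)$ is a $\Gamma$-Cartan pair and $A_0$ has no essential ideal of type~I, then there are continuum many pairwise non-isomorphic $D'\subseteq A_0$ such that $(A,D')$ is $\Gamma$-Cartan for the same grading.
\end{enumerate}
\end{thm}

\begin{proof}
Use Theorem~\ref{known} to present the given pair by a twist, with $\Gamma=\{0\}$ in (1) and (2). Lemma~\ref{recurrent} supplies the point $x$. For each $T$, Lemma~\ref{extlemma} gives a $\Gamma$-Cartan pair $(B_T,C_0(Y_T))$, whose groupoid is principal in case (2). By Proposition~\ref{blowiso} there is an equivariant isomorphism $\theta_T\colon A\to B_T$. By Lemma~\ref{count}, the subalgebras $\theta_T^{-1}(C_0(Y_T))$ fall into continuum many isomorphism classes.
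\end{proof}

A simple $C^*$-algebra of type~I is elementary, and an elementary $C^*$-algebra has exactly one Cartan subalgebra up to conjugacy \cite[\S2]{LR}. A separable $C^*$-algebra has at most continuum many closed subsets. We therefore obtain a complete count in the simple case.

\begin{cor}
The number of conjugacy classes of Cartan subalgebras in a separable simple $C^*$-algebra is $0$, $1$ or $2^{\aleph_0}$. It is $1$ if and only if the algebra is elementary.
\end{cor}

\section{Cartan pairs with Cantor spectrum}\label{cantor}

Throughout this section, $\Gamma=\{0\}$, $X$ is a Cantor set, and $x\in X$ is a recurrent point with trivial isotropy. Let $\sP$ be the set of partial isometries in $\sN$, including $0$. Every compact open bisection is the support of an element of $\sP$, since the line bundle is trivial over it. We shall twice use the following consequence of compactness.
\begin{equation}\label{onlyarrow}
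\parbox{0.85\textwidth}{Let $y,y'$ lie in the orbit of $x$, let $S$ be an open bisection containing the unique arrow from $y$ to $y'$, and let $C\subseteq G$ be compact. Then every element of $C$ with source close enough to $y$ and range close enough to $y'$ lies in $S$.}
\end{equation}

\subsection{Binary towers}
Consider clopen neighbourhoods $V_0\supseteq V_1\supseteq\cdots$ of $x$ and elements $m_k\in\sP$, $k\ge1$, such that
\[m_k^*m_k=1_{V_k},\qquad V_k\cap\alpha_{m_k}(V_k)=\emptyset,\qquad W_k:=V_k\cup\alpha_{m_k}(V_k)\subseteq V_{k-1}.\]
For $\sigma\in\{0,1\}^k$ put $m_\sigma=m_1^{\sigma_1}\cdots m_k^{\sigma_k}1_{V_k}$, $\alpha_\sigma=\alpha_{m_\sigma}$ and $V_\sigma=\alpha_\sigma(V_k)$. These $2^k$ sets are pairwise disjoint. Let $K_k$ be their union, and let $K=\bigcap_kK_k$. We call the elements $m_\tau m_\sigma^*$, with $\sigma,\tau\in\{0,1\}^k$, the \emph{matrix units of level $k$}. For $b$ in the corner of $1_{V_k}$ in any $C^*$-algebra containing $A$, put
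\[\iota_k(b)=\sum_{\sigma\in\{0,1\}^k}m_\sigma bm_\sigma^*.\]

Fix compact sets $C_0\subseteq C_1\subseteq\cdots$ covering $G$. Once $V_j$ and $m_j$ have been chosen for $j\le k$, \eqref{onlyarrow} shows that every sufficiently small clopen neighbourhood $U_k\subsetneq V_k$ of $x$ satisfies the following, for all $\sigma,\tau\in\{0,1\}^k$:
\begin{itemize}
\item $\alpha_\sigma(U_k)$ has diameter at most $2^{-k}$;
\item each element of $C_k$ with source in $\alpha_\sigma(U_k)$ and range in $\alpha_\tau(U_k)$ lies in $\supp(m_\tau m_\sigma^*)$.
\end{itemize}
We call $(V_k,m_k)_k$ a \emph{binary tower} if $W_{k+1}$ lies in such a set $U_k$ for every $k$. Thus binary towers can be built inductively, the only constraint at each step being that $W_{k+1}$ lie close enough to $x$.

\begin{lemma}\label{tower}
For a binary tower the following hold.
\begin{enumerate}
\item The sets $V_\sigma$ containing a given point of $K$ form a neighbourhood base at that point, and $K$ is nowhere dense.
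\item Every element of $G|_K$ lies in the support of a matrix unit. In particular, $K$ is \'etale and its points have trivial isotropy.
\item If $B\supseteq A$ and $b_k\in1_{V_k}B1_{V_k}$ is a bounded self-adjoint sequence, then $(\iota_k(b_k))_k$ is $K$-central.
\end{enumerate}
\end{lemma}

\begin{proof}
The diameters of the $V_\sigma$ tend to $0$, and $V_\sigma$ contains the non-empty set $\alpha_\sigma(V_k\setminus U_k)$, which misses $K$. This gives (1). Part (2) holds because $K\subseteq\bigcup_\sigma\alpha_\sigma(U_k)$ for all $k$, and the supports of the matrix units preserve $K$.

For (3), $\iota_k(b_k)$ lies in the corner of $1_{K_k}$ and commutes with the matrix units of level at most $k$. By uniform continuity the sequence asymptotically commutes with $D$, and $\|(1-d)\iota_k(b_k)\|\to0$ if $d|_K=1$. By (2) and compactness, each $n\in\sN_K$ is a finite sum of elements $m_\tau m_\sigma^*d$ with $d\in D$, plus an element whose support has source and range disjoint from $K$. So $\|[n,\iota_k(b_k)]\|\to0$.
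\end{proof}

In particular, for any projections $q_k\le1_{V_k}$ in $B$, the sequence
\begin{equation}\label{symm}
w_k=1-2\iota_k(q_k)=\exp(i\pi\iota_k(q_k))
\end{equation}
is $K$-admissible.

\subsection{Extensions of Thue--Morse type}
For a compact open set $Q=Q^{-1}\subseteq G$ containing $X$, put $Q^0=X$ and $G_Q=\bigcup_nQ^n$.

\begin{prop}\label{morse}
Suppose that $x$ is recurrent for $G_Q$, for some such $Q$. Then there are Cantor sets $Y_\xi$, $\xi\in\{0,1\}^{\mathbb N}$, obtained as in Section~\ref{ext}, such that the associated algebras $B_\xi$ are all isomorphic to $A$, while the groupoids $H_\xi=G\ltimes Y_\xi$ fall into continuum many isomorphism classes.
\end{prop}

\begin{proof}
Let $\ell(\gamma)=\min\{n:\gamma\in Q^n\}$, with $\ell=\infty$ off $G_Q$. This function is symmetric, subadditive, and locally constant on $G_Q$. Each $Q^nx$ is finite. So $G_Qx$ contains arbitrarily long arrows with range arbitrarily close to $x$.

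\emph{The construction.} Put $V_0=X$ and $\delta_0=0$. Given $U_{k-1}$ and $\delta_{k-1}$, put $\gamma_0=x$ and choose $\gamma_2,\gamma_3,\gamma_1\in G_Qx$, in that order, with ranges in $U_{k-1}$ and
\begin{equation}\label{lengths}
a_k:=\ell(\gamma_2)>2\delta_{k-1},\qquad b_k:=\ell(\gamma_3)>a_k+2\delta_{k-1},\qquad\ell(\gamma_1)>2b_k+2\delta_{k-1}.
\end{equation}
Put $\delta_k=\delta_{k-1}+b_k$. By \eqref{onlyarrow}, there are a clopen neighbourhood $V_k$ of $x$ and compact open bisections $S_{k,i}\ni\gamma_i$ with source $V_k$, where $S_{k,0}=V_k$, such that:
\begin{itemize}
\item the four sets $r(S_{k,i})$ are pairwise disjoint and lie in $U_{k-1}$;
\item $\ell$ is constant on each $S_{k,j}S_{k,i}^{-1}$;
\item every arrow from $r(S_{k,i})$ to $r(S_{k,j})$ of length at most $b_k+2\delta_{k-1}$ lies in $S_{k,j}S_{k,i}^{-1}$.
\end{itemize}
Let $m_k\in\sP$ have support $S_{k,1}$. This defines a binary tower.

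Fix $\xi=(\xi_k)_{k\ge1}$, and put $M_k=r(S_{k,2+\xi_k})$. Define a locally constant map $f\colon X\setminus K\to\Z/2$ by
\[f(\alpha_\sigma(y))=\sigma_1+\dots+\sigma_{k-1}+1_{M_k}(y)\qquad(k\ge1,\ \sigma\in\{0,1\}^{k-1},\ y\in V_{k-1}\setminus W_k).\]
It satisfies
\begin{equation}\label{parity}
f(\alpha_\sigma(y))=\sigma_1+\dots+\sigma_k+f(y)\qquad(\sigma\in\{0,1\}^k,\ y\in V_k\setminus K).
\end{equation}
Let $\rho\colon Y_\xi\to X$, $F$, $H_\xi$ and $B_\xi$ be given by Section~\ref{ext}, with $z_0=0$. The algebra $C(Y_\xi)$ is generated by projections, and the dense subspace $X_0$ has no isolated points. So $Y_\xi$ is a Cantor set. Put $P=F^{-1}(1)$ and $P_k=P\cap\rho^{-1}(V_k)$.

\emph{The isomorphism.} The algebra $B_\xi$ is generated by $A$ and the $K$-local projection $g=1_P$. Fix $k$, and write $m=m_{k+1}$ and $g'=1_{P_{k+1}}$. By \eqref{parity},
\[g1_{W_{k+1}}=g'+m(1-g')m^*.\]
The element $q_k=\frac12(1-m)g'(1-m^*)$ is a projection under $1_{W_{k+1}}$. Conjugation by $1-2q_k$ sends $g'$ to $mg'm^*$ and fixes $m(1-g')m^*$. So it sends $g1_{W_{k+1}}$ to $mm^*\in D$. By \eqref{parity}, for $\sigma\in\{0,1\}^k$ the part of $g$ over $\alpha_\sigma(W_{k+1})$ is $m_\sigma g1_{W_{k+1}}m_\sigma^*$ or $m_\sigma(1-g)1_{W_{k+1}}m_\sigma^*$. Also $g(1-1_{K_{k+1}})\in D$. Hence the unitaries \eqref{symm} satisfy $w_k^*gw_k\in D$, and Theorem~\ref{criterion} gives $B_\xi\cong A$.

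\emph{Recovering $\xi$.} Let $\tilde Q\subseteq H_\xi$ be the preimage of $Q$. Its length function is the pullback of $\ell$. We shall show that the isomorphism class of the triple $(H_\xi,\tilde Q,P)$ determines $\xi$. A second countable groupoid has only countably many compact open subsets. So it will follow that each isomorphism class of groupoids contains $H_\xi$ for only countably many $\xi$.

Let $n_k=a_k$ if $\xi_k=0$, and $n_k=b_k$ if $\xi_k=1$. The set $P_{k-1}$ contains $\rho^{-1}(M_k)$ and lies over $V_k\cup r(S_{k,1})\cup M_k$. By \eqref{lengths}, the arrows in $S_{k,1}S_{k,i}^{-1}$ with $i\ne1$ are longer than $b_k+2\delta_{k-1}$. Therefore:
\begin{equation}\label{short}
\parbox{0.85\textwidth}{If $\eta\in H_\xi$ has both ends in $P_{k-1}$ and $0<\ell(\eta)\le b_k+2\delta_{k-1}$, then $\ell(\eta)=n_k$ and one end of $\eta$ lies in $P_k$. Every point of $P_k$ is the source of such an arrow.}
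\end{equation}
For $E\subseteq Y_\xi$, let $\partial_nE$ be the set of sources of arrows of length $n$ with both ends in $E$. Put $E_0=P$ and $E_k=\partial_{n_k}E_{k-1}$. We claim that
\[P_k\subseteq E_k\subseteq r(\tilde Q^{\delta_k}P_k).\]
This is clear for $k=0$. Assume it for $k-1$. The first inclusion for $k$ follows from \eqref{short}. Next let $n\in\{a_k,b_k\}$ and $y\in\partial_nE_{k-1}$. Composing with arrows of length at most $\delta_{k-1}$ at both ends, we find an arrow $\eta$ with both ends in $P_{k-1}$, such that $|\ell(\eta)-n|\le2\delta_{k-1}$ and $y\in r(\tilde Q^{\delta_{k-1}}s(\eta))$. By \eqref{lengths} and \eqref{short}, $\ell(\eta)=n_k=n$ and $y\in r(\tilde Q^{\delta_k}P_k)$. This proves the claim.

Since $P_k\ne\emptyset$, the same argument shows that $n_k$ is the unique $n\in\{a_k,b_k\}$ with $\partial_nE_{k-1}\ne\emptyset$. The numbers $a_k,b_k$ do not depend on $\xi$. So $\xi$ is determined recursively by $(H_\xi,\tilde Q,P)$.
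\end{proof}

\subsection{Folding}\label{folding}
The hypothesis of Proposition~\ref{morse} fails for AF groupoids, among others. We now show that it can always be arranged, by adjoining a normalizer instead of a projection.

\begin{prop}\label{fold}
There is a Cartan pair $(B,\tilde D)$ with $B\cong A$ whose groupoid $H$ has the following properties. Its unit space is a Cantor set. For some $Q$, it has a point with trivial isotropy that is recurrent for $H_Q$. It is principal if $G$ is.
\end{prop}

\begin{proof}
Say that a partial isometry $v$ \emph{halves} a projection $q$ if $v^*v+vv^*=q$. If $q\neq0$, then $v$ generates a copy of $M_2$ with unit $q$.

\emph{The construction.} We build a binary tower together with elements $e_k\in\sP$ such that $e_k$ halves $1_{V_k}$ and $1_{U_k}\le e_k^*e_k$. At step $k$, recurrence gives a clopen neighbourhood $V$ of $x$ and elements $v_0=1_V,v_1,v_2,v_3\in\sP$ with source projection $1_V$ and pairwise disjoint ranges in $U_{k-1}$, where $U_{-1}=X$. Put $V_k=V\cup\alpha_{v_1}(V)$, $e_k=v_1$ and, if $k\ge1$, $m_k=v_2+v_3v_1^*$. Then choose $U_k\subseteq V$.

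For $k\ge1$, the element $e_k'=e_k+m_ke_km_k^*$ halves $1_{W_k}$. Therefore
\[z_k=e_k(1-1_{W_{k+1}})+e_ke_{k+1}'e_k^*\in\sP\]
halves $1_{V_k\setminus W_{k+1}}$, and $\iota_k(z_k)$ halves $1_{K_k\setminus K_{k+1}}$.

Let $X_1$ be the set of points of $X_0=X\setminus r(s^{-1}(K))$ with trivial isotropy. It is dense and invariant. Taking one regular representation for each orbit in $X_1$, we represent $A$ faithfully on $\ell^2(X_1)$. Here $D$ acts by multiplication and $\sP$ acts by weighted partial permutations. The faithful diagonal expectation $\mathbb E$ onto $\ell^\infty(X_1)$ extends the expectation $A\to D$. Define
\[e=\sum_{k\ge0}\iota_k(z_k)\quad\text{(strong convergence)},\qquad B=C^*(A,e).\]
Then $e$ is a weighted partial permutation that halves $1_{V_0}$. By construction,
\begin{equation}\label{eprop}
e\text{ commutes with all matrix units, and }e(1-1_{K_k})\in\sP\text{ for all }k.
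\end{equation}

\emph{The isomorphism.} By \eqref{eprop}, $e$ is $K$-local. Moreover, $e1_{W_{k+1}}$ and $m_{k+1}$ generate commuting copies of $M_2$ with unit $1_{W_{k+1}}$. Write the flip unitary of this copy of $M_2\otimes M_2$ as $1_{W_{k+1}}-2q_k$. It conjugates $e1_{W_{k+1}}$ to $m_{k+1}$. Since $e1_{K_{k+1}}=\iota_k(e1_{W_{k+1}})$, the unitaries \eqref{symm} satisfy
\[w_k^*ew_k=e(1-1_{K_{k+1}})+\iota_k(m_{k+1})\in A.\]
Theorem~\ref{criterion} gives $B\cong A$.

\emph{A local normal form.} The symmetry $t=e+e^*+1-1_{V_0}$ normalizes $D$. Indeed, by \eqref{eprop} it conjugates into $D$ every element of $D$ that is constant on each $V_\sigma$ of some level, and such elements are dense. Thus $ed=(tdt)e$ and $e^*d=(tdt)e^*$, with $tdt\in D$, for all $d\in D$.

Let $\sS$ be the semigroup generated by $\sP$, $e$ and $e^*$. Say that operators $b,b'$ \emph{agree near} $y\in X$ if $b1_U=b'1_U$ for some clopen neighbourhood $U$ of $y$. We claim that each $b\in\sS$ has the following properties.
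\begin{enumerate}
\item[(a)] Near each $y\in X_0$, $b$ agrees with an element $m\in\sP$.
\item[(b)] Near each $y\in K$, $b$ agrees with an element $m\mu$, where $m\in\sP$ and $\mu\in\{1,e,e^*,e^*e,ee^*\}$.
\end{enumerate}
Both forms are preserved under left multiplication by $\sP$. By induction on word length, it suffices to consider left multiplication by $e$, the case of $e^*$ being the same. If $\alpha_m(y)$ is undefined or lies outside $K$, then $em$ agrees near $y$ with an element of $\sP$, by \eqref{eprop}. This settles (a). If $y$ and $\alpha_m(y)$ both lie in $K$, then Lemma~\ref{tower}(2) shows that $m$ agrees near $y$ with $m_\tau m_\sigma^*u$ for some unitary $u\in D$. So $em$ agrees near $y$ with $m_\tau m_\sigma^*(tut)e$. Finally, agreement near a point of $K$ is preserved under right multiplication by $\mu$, because $\mu$ commutes with every $1_{V_\sigma}$. This proves (b).

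\emph{The Cartan subalgebra.} Let $\tilde D\subseteq B\cap\ell^\infty(X_1)$ be generated by $D$ and the projections $me^*em^*$, $m\in\sP$. Let $b\in\sS$. By (a), $\mathbb E(b)$ agrees with an element of $D$ near each point of $X_0$. Now consider (b). If $\alpha_m$ does not fix $y$, then $\mathbb E(b)$ agrees with $0$ near $y$. If it does, then $m$ agrees near $y$ with an element of $D$, since $yGy$ is trivial. In either case,
\begin{equation}\label{nearK}
\text{near each point of $K$, $\mathbb E(b)$ agrees with an element of $D+De^*e$.}
\end{equation}
The identity $\mathbb E(b)mm^*=m\mathbb E(m^*bm)m^*$, for $m\in\sP$, deals with the other points of $X\setminus X_0$. By compactness, $\mathbb E(b)\in\tilde D$. Hence $\mathbb E(B)=\tilde D=B\cap\ell^\infty(X_1)$. This algebra is normalized by $\sS$. It is maximal abelian in $B$, because the commutant of $D$ is $\ell^\infty(X_1)$. So $(B,\tilde D)$ is a Cartan pair.

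Write $\tilde D=C(Y)$, and let $\rho\colon Y\to X$ be dual to $D\subseteq\tilde D$. The algebra $\tilde D$ is generated by projections that are continuous on $X_1$. So $Y$ is totally disconnected and contains $X_1$ as a dense subspace, and hence is a Cantor set. By \eqref{nearK}, the fibre over a point of $K$ has at most two points, distinguished by $e^*e$. By \eqref{eprop}, $\alpha_e$ and $\alpha_{e^*}$ preserve this fibre. So it has exactly two points, and they are joined by an arrow in the support of $e$.

\emph{The groupoid.} Since $\sS$ spans a dense subspace of $B$, every arrow of $H$ is a germ of $\alpha_b$ for some $b\in\sS$. Suppose that $\alpha_b$ fixes a point over $y\in K$, and write $b$ near $y$ as in (b). Then $\alpha_m(y)=y$, so $m$ agrees near $y$ with an element of $D$. Thus $\alpha_\mu$ has a fixed point, so $\mu$ is a projection and the germ is trivial. It follows that all points over $X\setminus X_0$ have trivial isotropy in $H$. By (a), so do all points over $X_1$. In particular, $H$ is principal if $G$ is.

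Let $Q\subseteq H$ be the union of $Y$ and the supports of $e_0,e_0^*,e,e^*$. The element $\iota_k(e_ke_{k+1}'e_k^*)$ is a restriction of $e$, and
\[\iota_{k+1}(e_{k+1})=\iota_k(e_{k+1}')=\iota_k(e_k)^*\,\iota_k(e_ke_{k+1}'e_k^*)\,\iota_k(e_k).\]
By induction, every $\iota_k(e_k)$ is supported in $H_Q$. Take $\tilde x\in\rho^{-1}(x)$. The points $\alpha_{e_k}(\tilde x)$ lie in the $H_Q$-orbit of $\tilde x$, over $V_k\setminus\{x\}$. They therefore accumulate at a point of $\rho^{-1}(x)$. That point belongs to the same $H_Q$-orbit, so it is recurrent for $H_Q$.
\end{proof}

Combining the two constructions gives the second main theorem.

\begin{thm}\label{mainthm2}
Let $A$ be a separable $C^*$-algebra.
\begin{enumerate}
\item If $A$ has a Cartan subalgebra with Cantor spectrum and no essential ideal of type~I, then $A$ has continuum many pairwise non-conjugate Cartan subalgebras with Cantor spectrum.
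\item If $A$ has a $C^*$-diagonal with Cantor spectrum and is not of type~I, then $A$ has continuum many pairwise non-conjugate $C^*$-diagonals with Cantor spectrum.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{known} and Lemma~\ref{recurrent} place us in the setting of this section. By Proposition~\ref{fold}, we may change the Cartan subalgebra so that the hypothesis of Proposition~\ref{morse} holds. That proposition gives Cartan subalgebras of $A$ with Cantor spectrum whose groupoids fall into continuum many isomorphism classes. Conjugate Cartan subalgebras have isomorphic groupoids, and both constructions preserve principality.
\end{proof}

\section{Examples}\label{ex}

Two topologically free actions are continuously orbit equivalent if and only if their transformation groupoids are isomorphic \cite[Theorem~1.2]{Li18}. When $G=\Lambda\ltimes X$ is untwisted, Section~\ref{ext} produces an almost one-to-one extension $Y\to X$ of $\Lambda$-spaces, and $B=C_0(Y)\rtimes_r\Lambda$.

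\begin{cor}\label{actions}
Let a countable group $\Lambda$ act minimally and topologically freely on an infinite compact metrizable space $X$. Consider the minimal, topologically free, almost one-to-one extensions $Y\to X$ for which
\[C(Y)\rtimes_r\Lambda\cong C(X)\rtimes_r\Lambda.\]
\begin{enumerate}
\item There are continuum many such extensions with pairwise non-homeomorphic spaces $Y$.
\item Suppose that $X$ is a Cantor set. Suppose also that $\Lambda$ is finitely generated, or that the action is free and $\Lambda$ is not locally finite. Then there are continuum many such extensions on Cantor sets, no two of which are continuously orbit equivalent.
\end{enumerate}
\end{cor}

\begin{proof}
Every point of $X$ is recurrent, and some point has trivial stabilizer. So (1) follows from Proposition~\ref{blowiso} and Lemma~\ref{count}. For (2) we apply Proposition~\ref{morse}. If $\Lambda$ is finitely generated, we can take $G_Q=G$. In the other case, let $\Lambda_0\subseteq\Lambda$ be an infinite finitely generated subgroup, and take $G_Q=\Lambda_0\ltimes X$. Choose $x$ in a minimal closed $\Lambda_0$-invariant set. By freeness this set is infinite, so $x$ is recurrent for $G_Q$.
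\end{proof}

Locally finite groups must be excluded from (2). Their free Cantor actions have AF groupoids, and by Krieger's theorem \cite{Kri} such groupoids are isomorphic whenever their $C^*$-algebras are.

\begin{example}
Let the free group $\mathbb F_2$ act on its profinite completion $X$, with Haar measure. The factor $L^\infty(X)\rtimes\mathbb F_2$ has a unique Cartan subalgebra up to unitary conjugacy \cite{OP}. Nevertheless, its weakly dense subalgebra $C(X)\rtimes_r\mathbb F_2$ has continuum many non-conjugate diagonals, each arising from a free minimal Cantor action of $\mathbb F_2$. The measure does not see the difference. Indeed, in Proposition~\ref{morse} the set $V_{k-1}$ contains four disjoint translates of $V_k$. So $K_k$ has measure at most $2^{-k}$, and $\rho$ is one-to-one almost everywhere.
\end{example}

\begin{example}
The standard diagonal of a unital, simple, infinite-dimensional AF algebra has Cantor spectrum. By Theorem~\ref{mainthm2}, every such algebra has continuum many non-conjugate diagonals with Cantor spectrum. By Krieger's theorem, at most one of the non-isomorphic groupoids obtained in the proof is AF. For the CAR algebra this enlarges the countable family of \cite{KW}, and the isomorphisms do not come from classification.
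\end{example}

\begin{example}
Li and Raad \cite{LRa} constructed $C^*$-diagonals in Villadsen algebras, including algebras that are not $\mathcal Z$-stable. By Theorem~\ref{mainthm1}, each of these has continuum many non-isomorphic diagonals. Taking $Z$ to be the Hilbert cube in Proposition~\ref{blowiso} also shows that every algebra covered by Theorem~\ref{mainthm1}(1) or (2) has a Cartan subalgebra with infinite-dimensional spectrum.
\end{example}

\begin{example}
A twisted $C^*$-algebra of a countable row-finite $k$-graph without sources, with its gauge action and canonical abelian subalgebra, is a $\Z^k$-Cartan pair \cite[\S7]{BFPR}. Theorem~\ref{mainthm1}(3) applies whenever the fixed point algebra is simple and non-elementary, as it is for the Cuntz algebras $\mathcal O_n$ with $2\le n<\infty$. The algebra and its gauge action then arise from continuum many non-isomorphic graded twists. So, for every such algebra, the rigidity result of \cite[\S6]{BFPR} fails if the isomorphism is only required to be equivariant.
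\end{example}

\begin{thebibliography}{99}

\bibitem{AP} C. A. Akemann and G. K. Pedersen, \emph{Central sequences and inner derivations of separable $C^*$-algebras}, Amer. J. Math. \textbf{101} (1979), 1047--1061.

\bibitem{AK} H. Ando and E. Kirchberg, \emph{Non-commutativity of the central sequence algebra for separable non-type I $C^*$-algebras}, J. Lond. Math. Soc. (2) \textbf{94} (2016), 280--294.

\bibitem{Arv} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{BR} S. Barlak and S. Raum, \emph{Cartan subalgebras in dimension drop algebras}, J. Inst. Math. Jussieu \textbf{20} (2021), 725--755.

\bibitem{Bla} B. Blackadar, \emph{Symmetries of the CAR algebra}, Ann. of Math. (2) \textbf{131} (1990), 589--623.

\bibitem{Bor} K. Borsuk, \emph{Theory of retracts}, PWN, Warsaw, 1967.

\bibitem{BH} M. Boyle and D. Handelman, \emph{Entropy versus orbit equivalence for minimal homeomorphisms}, Pacific J. Math. \textbf{164} (1994), 1--13.

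\bibitem{BFPR} J. H. Brown, A. H. Fuller, D. R. Pitts, and S. A. Reznikoff, \emph{Graded $C^*$-algebras and twisted groupoid $C^*$-algebras}, New York J. Math. \textbf{27} (2021), 205--252.

\bibitem{Dad} M. Dadarlat, \emph{Reduction to dimension three of local spectra of real rank zero $C^*$-algebras}, J. Reine Angew. Math. \textbf{460} (1995), 189--212.

\bibitem{DPS} R. J. Deeley, I. F. Putnam, and K. R. Strung, \emph{Non-homogeneous extensions of Cantor minimal systems}, arXiv:1907.04153.

\bibitem{Dix} J. Dixmier, \emph{Von Neumann algebras}, North-Holland, Amsterdam, 1981.

\bibitem{Flo} E. E. Floyd, \emph{A nonhomogeneous minimal set}, Bull. Amer. Math. Soc. \textbf{55} (1949), 957--960.

\bibitem{GPS95} T. Giordano, I. F. Putnam, and C. F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem{GPS04} \bysame, \emph{Affable equivalence relations and orbit structure of Cantor dynamical systems}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 441--475.

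\bibitem{Gli} J. Glimm, \emph{Type I $C^*$-algebras}, Ann. of Math. (2) \textbf{73} (1961), 572--612.

\bibitem{Kom} F. Komura, \emph{Cartan-preserving $*$-automorphism groups: realization and obstructions for compact abelian groups}, arXiv:2607.18844.

\bibitem{KS} G. Kopsacheilis and P. Sibbel, \emph{Cartan subalgebras of the Toeplitz algebra}, arXiv:2612.03999.

\bibitem{KW} G. Kopsacheilis and W. Winter, \emph{Paper-folding models for the CAR algebra}, arXiv:2508.04837.

\bibitem{Kri} W. Krieger, \emph{On a dimension for a class of homeomorphism groups}, Math. Ann. \textbf{252} (1980), 87--95.

\bibitem{Kum} A. Kumjian, \emph{On $C^*$-diagonals}, Canad. J. Math. \textbf{38} (1986), 969--1008.

\bibitem{Li18} X. Li, \emph{Continuous orbit equivalence rigidity}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 1543--1563.

\bibitem{Li20} \bysame, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020), 653--699.

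\bibitem{LRa} X. Li and A. I. Raad, \emph{Constructing $C^*$-diagonals in AH-algebras}, arXiv:2111.11765.

\bibitem{LR} X. Li and J. Renault, \emph{Cartan subalgebras in $C^*$-algebras. Existence and uniqueness}, Trans. Amer. Math. Soc. \textbf{372} (2019), 1985--2010.

\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010), 713--749.

\bibitem{Ped} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, London, 1979.

\bibitem{PV} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. \textbf{212} (2014), 141--198.

\bibitem{Ren} J. Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008), 29--63.

\bibitem{Ror} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci., vol.~126, Springer, Berlin, 2002, 1--145.

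\bibitem{Sug} F. Sugisaki, \emph{The relationship between entropy and strong orbit equivalence for the minimal homeomorphisms (I)}, Internat. J. Math. \textbf{14} (2003), 735--772.

\bibitem{Suz} Y. Suzuki, \emph{Group $C^*$-algebras as decreasing intersection of nuclear $C^*$-algebras}, arXiv:1410.8347.

\end{thebibliography}

\end{document}
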